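\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{procedure}{Procedure}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}}

\title{Linear programming is $\PP$-complete at inverse-polynomial accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
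Multiplicative weight methods solve normalized linear programs (LPs) of size $N$ to accuracy $\epsilon$ in parallel time $\poly(\log N,1/\epsilon)$, whereas the classical $\PP$-hardness proofs for LPs need exponentially small $\epsilon$. We close this gap. For every constant $\gamma>0$, we give a logarithmic-space reduction from evaluating a circuit of size $S$ and depth $T$ to testing feasibility of a normalized LP at accuracy $1/(TS^{\gamma})$. Consequently, approximating zero-sum games, packing LPs, and maximum margins to accuracy $N^{-c}$ is $\PP$-complete for every $c>0$. The known parallel time $\tilde O(1/\epsilon)$ for normalized LPs has the optimal exponent among all algorithms of polynomial work, unless every problem in $\PP$ has polynomial-size circuits of arbitrarily small polynomial depth. As an application, we show that optimizing over a fixed polytope is $\PP$-hard to approximate within a polynomial factor under logarithmic-space reductions; the reduction of Kalai, Raz, and Regev [ITCS '16] has quasi-polynomial size.

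Like Chia, Li, Lin, and Wang, we carry an iterative computation by short sampled descriptions of its states. To make the descriptions logarithmically short, and to let an LP enforce them, we use two techniques:
\begin{itemize}
\item Tournament sampling: a linear fingerprint with logarithmic seed, logarithmic length, and inverse-polynomial error, built from steps that each combine two symbols using a constant number of random bits.
\item Witness tracking: an adaptive analysis, governed by a multiplicative weight, that follows one wrong symbol from each fingerprint to the preceding one.
\end{itemize}
\end{abstract}

\section{Introduction}
Linear programming is a standard example of a problem that has polynomial-time algorithms and appears to be inherently sequential. In applications the constraints usually need to hold only approximately, and then the parallel complexity depends on the accuracy. We work with the normal form
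\begin{align}\label{eq:res}
\res(A):=\min_{x\in\Delta_n}\|Ax\|_1,\qquad \Delta_n:=\Big\{x\in\mathbb{R}^n: x\ge0,\ \sum_j x_j=1\Big\},
\end{align}
where every column of the $m\times n$ matrix $A$ has $\ell_1$-norm at most $1$. A system $Bx=b$, $x\ge0$ with a given bound on $\|x\|_1$ takes this form after adding a slack variable, homogenizing, and scaling. We write $N$ for the length of the input.

For moderate accuracy there are fast parallel algorithms. The multiplicative weight method \cite{AHK12} approximates zero-sum games \cite{GK95}, packing LPs \cite{LN93}, and mixed packing-covering LPs \cite{You01,MRWZ16} in $\poly(\log N,1/\epsilon)$ rounds. Sherman's area-convexity method \cite{She17,JT23} approximates \eqref{eq:res}, also called a box-simplex game, in $\tilde O(1/\epsilon)$ rounds of matrix-vector products.\footnote{$\tilde O$ hides factors polylogarithmic in $N/\epsilon$.}

For exact computation there is hardness. Linear programming is $\PP$-hard \cite{DLR79}, even for packing LPs \cite{TX98}, and so is approximating the objective subject to exact constraints \cite{Ser91,Meg92}. These reductions represent each gate of a circuit by a variable. An error in the constraints can double at every gate, so they need $\epsilon$ to be exponentially small in the depth of the circuit.

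This leaves the regime $\epsilon=1/\poly(N)$, in which multiplicative weight methods run in polynomial time. \emph{Is linear programming $\PP$-complete at this accuracy, and can the exponent of $1/\epsilon$ in its parallel time be lowered?} Interactive and no-signaling proofs give reductions that tolerate small errors, but the resulting LPs have quasi-polynomial size (see Section~\ref{sec:related}). They do not prove $\PP$-completeness, and they do not exclude a solver of depth $(N/\epsilon)^{o(1)}$ even if circuit evaluation needs polynomial depth. In this paper we answer both questions.

\subsection{Main results}
We consider the following promise problem.
\begin{definition}[LP feasibility at accuracy $\epsilon$]\label{def:feas}
The input is a rational matrix $A$ whose columns have $\ell_1$-norm at most $1$, and an integer $1/\epsilon$ written in unary. The task is to decide whether $\res(A)=0$ or $\res(A)\ge\epsilon$.
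\end{definition}

Our main result is that accuracy $\epsilon$ is enough to simulate almost $1/\epsilon$ steps of an arbitrary parallel computation.
\begin{theorem}[informal; see Theorem~\ref{thm:main}]\label{thm:informal}
For every constant $\gamma>0$, evaluating a circuit of size $S$ and depth $T$ reduces in logarithmic space to LP feasibility at accuracy $1/(TS^{\gamma})$.
\end{theorem}

In particular, the problem of Definition~\ref{def:feas} is $\PP$-complete. So are several problems to which multiplicative weights are commonly applied.
\begin{corollary}[informal; see Corollary~\ref{cor:complete}]\label{cor:complete-informal}
For every constant $c>0$, it is $\PP$-complete to approximate to accuracy $N^{-c}$ the value of a zero-sum game, the optimum of a packing LP, or the maximum margin of a set of points.
\end{corollary}
None of these problems can therefore be solved with polynomial work and depth $\poly(\log(N/\epsilon))$ unless $\NC=\PP$. Because the reduction nearly preserves depth, it also gives a tight exponent from a qualitative assumption.
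\begin{corollary}[informal; see Corollary~\ref{cor:tight}]
Suppose that LP feasibility, or mixed packing-covering feasibility, can be tested with polynomial work and depth $\epsilon^{-(1-c)}N^{o(1)}$ for some $c>0$. Then, for every $\alpha>0$, every language in $\PP$ has polynomial-size circuits of depth $O(\ell^{\alpha})$ on inputs of length $\ell$.
\end{corollary}
For LP feasibility this matches the upper bound of \cite{She17,JT23}. It applies to all algorithms of polynomial work, including those that invert matrices.

As an application, we consider linear programming with preprocessing \cite{KRR16}, where the polytope depends only on the input length and the input is a nonnegative objective. We show that approximating the optimum within a factor $N^{\Omega(1)}$ is $\PP$-hard under logarithmic-space reductions (Corollary~\ref{cor:fixed}).

\subsection{Techniques}
\hd{Sampled descriptions of an iteration.}
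Chia, Li, Lin, and Wang \cite{CLLW20} run the matrix multiplicative weight method on iterates that are too large to write down. In every round they draw a fresh sample, keep a short description of the iterate, and use it only to estimate a few inner products. We use a similar scheme in a reduction.

Our iterate is the vector of gate values at time $t$. For a random seed $r$, its description is a short list $H_t(r)$ of linear combinations of these values, called a \emph{digest}. The LP has one variable for every possible value of every digest. The only inner product that matters is the mass $\beta_t$ that a solution puts on wrong values, averaged over $r$. We add constraints that force $(1-\delta)\beta_t\le\beta_{t-1}$ for an inverse-polynomial $\delta$. Errors then add up over time instead of doubling. For the LP to have polynomial size, a seed, a digest, and everything inspected by one constraint must fit in $O(\log S)$ bits.

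\hd{Tournament sampling.}
The usual locally checkable fingerprint is a random value of a multilinear extension. It can be seen as a knockout tournament: in each of $\log S$ rounds, symbols are paired and $(Y,Y')$ is replaced by $Y+\xi Y'$ for a random field element $\xi$. One unlucky $\xi$ erases an error. An inverse-polynomial $\delta$ therefore needs $\Omega(\log S)$ bits in each round, and $\Omega(\log^2S)$ bits in total.

We work over a field of constant size and keep the loser $Y'$ as well. It moves to the next \emph{level}, where it plays other losers, and it is discarded only after level $L=\Theta(\log S)$. An error is now erased only after $L+1$ unlucky rounds. With level sizes given by Fibonacci numbers, $O(\log S)$ rounds leave exactly one symbol on each level. The schedule comes from Berlekamp's codes with feedback \cite{Ber68}, or equivalently from searching with lies \cite{Spe92}. What we add is its use as a linear fingerprint that an LP can check.

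\hd{Witness tracking.}
An error can take polynomially many routes through the tournament, and no constraint can inspect all of them. However, the analysis knows the true gate values and can choose a route adaptively. The LP holds a local distribution for every route, with consistent marginals, as in Sherali--Adams relaxations \cite{SA90} and no-signaling proofs \cite{KRR14}. We pass from time $t$ to time $t-1$ by sum-check \cite{LFKN92,GKR15} over the same small field, taking a step of binary search after an unlucky round. A single weight, multiplied by the field size after every unlucky round, controls both stages.

\subsection{Related work}\label{sec:related}
Earlier results on the limits of approximate LP solvers fall into two groups.

First, there are reductions based on proof systems. A public-coin proof whose entire state takes $s$ bits is a Markov decision process with $2^{O(s)}$ states \cite{Con89}. If it runs in polynomial time, the associated LP tolerates errors of $2^{-O(s)}/\poly(S)$. Fortnow and Lund \cite{FL93} give such proofs for $\PP$ with $s=O(\log^2S/\log\log S)$. This yields LPs of size $S^{O(\log S/\log\log S)}$, the best earlier bound that we know. Kalai, Raz, and Regev \cite{KRR16} use the no-signaling proofs of \cite{KRR14} to prove hardness of approximation over a fixed polytope. Their reduction takes polylogarithmic space and quasi-polynomial time.

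Goldwasser, Kalai, and Rothblum \cite{GKR15} give public-coin proofs for $\PP$ with a logarithmic-space verifier, which may seem to imply Corollary~\ref{cor:complete-informal}. We do not see how to derive it from their protocol. For circuits of polynomial depth the field has polynomial size, so storing a point in logarithmic space requires a constant number of variables of polynomial degree. The verifier need not copy a sum-check message to its work tape. But the message must be fixed before the prover learns the evaluation point, so in a Markov decision process it is part of the state. With $v$ variables of degree $h$ and $(h+1)^v\ge S$, a point and a message take order $(v+h)\log S$ bits, which returns the Fortnow--Lund bound. Our LP does not come from a Markov decision process.

Second, there are lower bounds for algorithms that see the input through an oracle, going back to Nemirovski's work on parallel convex optimization \cite{Nem94}. Diakonikolas and Kornowski \cite{DK26} recently determined the deterministic matrix-vector complexity of packing and covering LPs up to a logarithmic factor. Such bounds are unconditional, but they do not apply to an algorithm that reads the whole matrix in one parallel step. For explicit packing LPs, Kyng, Wang, and Zhang \cite{KWZ20} give conditional lower bounds on work rather than depth.

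\subsection{Open questions}
\begin{itemize}
\item What is the optimal exponent of $1/\epsilon$ for zero-sum games and for pure packing LPs? Our reductions to these two problems lose a polynomial factor in accuracy.
\item Can the hard instances be made Markov decision processes with polynomially many states, polynomial horizon, and a constant gap?
\end{itemize}

\hd{Organization.}
Section~\ref{sec:prelim} fixes notation and arithmetizes circuits. Sections~\ref{sec:tournament} and~\ref{sec:tracking} present the two techniques, Section~\ref{sec:lp} builds the LP, and Section~\ref{sec:main} proves the main theorem. The remaining proofs are in the appendices.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
Logarithms are to base $2$. A parallel algorithm is a logspace-uniform family of Boolean circuits of fan-in two, and its work is its size. We use three standard facts \cite{GHR95}: circuit evaluation is $\PP$-complete under logarithmic-space reductions; every language in $\PP$ has logspace-uniform circuits of polynomial size; and a function computable in logarithmic space has such circuits of depth $O(\log^2\ell)$ on inputs of length $\ell$.

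Throughout, $\F$ is a field of prime order $q$, where $q$ is a constant chosen in Claim~\ref{clm:param}. Juxtaposition of vectors denotes concatenation.

\subsection{Symbols and relations}
Fix a circuit with $S=2^d$ gates, a bound $1\le T\le S$ on its depth, and an input $w$. Identify the gates with $\{0,1\}^d$, the output gate being $0^d$. A gate $g$ has predecessors $g',g''$ and a multilinear polynomial $\phi_g:\F^2\to\F$ that agrees with its Boolean function. An input gate is its own predecessor and copies its value. Let $a_0(g)$ be the corresponding bit of $w$ for an input gate, and $0$ for other gates. Set
\[
a_t(g)=\phi_g\big(a_{t-1}(g'),a_{t-1}(g'')\big).
\]
By induction on depth, $a_T(0^d)$ is the output of the circuit.

We use a set of formal \emph{symbols}. Each has a \emph{true value} in $\F$, which depends on $w$. A \emph{relation} is a condition on at most $q$ symbols that does not depend on $w$ and is satisfied by the true values for every $w$. Only the relations listed here and in Procedure~\ref{proc:tournament} are used.

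Let $\eq(y,g)=\prod_i\big(y_ig_i+(1-y_i)(1-g_i)\big)$ and $\hat a_t(y)=\sum_g\eq(y,g)a_t(g)$. For $y,u,v\in\F^d$ define
\[
\Gamma_{y,u,v}(\lambda,\lambda')=\sum_g\eq(y,g)\,\eq(u,g')\,\eq(v,g'')\,\phi_g(\lambda,\lambda').
\]
For $0\le t\le T$ and $y\in\F^d$, the symbol $X_t(y)$ has true value $\hat a_t(y)$. For $1\le t\le T$, $y\in\F^d$, and $z\in\F^j$ with $0\le j\le 2d$, the symbol $P_t(y;z)$ has true value
\[
\sum_{uv\,\in\,\{z\}\times\{0,1\}^{2d-j}}\Gamma_{y,u,v}\big(\hat a_{t-1}(u),\hat a_{t-1}(v)\big).
\]
For $j=0$ this sum is $\hat a_t(y)$, and we regard $P_t(y;\varnothing)$ and $X_t(y)$ as the same symbol. The summand has degree at most $2$ in each coordinate of $uv$. Hence the following are relations, the first two for $j<2d$:
\begin{align}
&P_t(y;z)=P_t(y;z0)+P_t(y;z1),\label{eq:sum}\\
&\zeta\mapsto P_t(y;z\zeta)\text{ is a polynomial of degree at most $2$ on }\F,\label{eq:deg}\\
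&P_t(y;uv)=\Gamma_{y,u,v}\big(X_{t-1}(u),X_{t-1}(v)\big).\label{eq:end}
\end{align}

\subsection{Local weights}
A \emph{view} is a set $V$ of symbols. Let $\Sigma(V)$ be the set of assignments $\sigma:V\to\F$ that satisfy every relation whose symbols all lie in $V$. A symbol is \emph{wrong} under $\sigma$ if $\sigma$ does not give it its true value. An assignment is wrong if some symbol is wrong under it.

The variables of our LP will be nonnegative weights $p_V(\sigma)$ for $\sigma\in\Sigma(V)$. We do not assume that they sum to one. For $G\subseteq\Sigma(V)$, write $p_V(G)=\sum_{\sigma\in G}p_V(\sigma)$. If $U\subseteq V$, restriction maps $\Sigma(V)$ into $\Sigma(U)$, so $p_V$ has a marginal $p_V|_U$ on $\Sigma(U)$. Put $\err(U,V)=\|p_V|_U-p_U\|_1$. Then
\begin{align}\label{eq:transfer}
\big|p_V(\{\sigma:\sigma|_U\in G\})-p_U(G)\big|\le\err(U,V)\qquad\text{for all }G\subseteq\Sigma(U).
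\end{align}

\section{The main reduction}
The reduction has three building blocks. We begin with the identity behind the tournament schedule. Let $F_e=1$ for all integers $e\le2$, and let $F_e=F_{e-1}+F_{e-2}$ for $e\ge3$.
\begin{claim}\label{clm:fib}
For every integer $e$, we have $\lceil F_e/2\rceil+\lfloor F_{e-3}/2\rfloor=F_{e-1}$.
\end{claim}
\begin{proof}
For $e\le3$ both sides equal $1$. For $e\ge4$ we have $F_e+F_{e-3}=F_{e-1}+F_{e-2}+F_{e-3}=2F_{e-1}$. Thus $F_e$ and $F_{e-3}$ have the same parity, and the two roundings cancel.
\end{proof}

Next we fix the parameters. Let $\eta\in(0,1/2)$ be a rational constant and $L=\lceil\eta d\rceil$. A \emph{pattern} is a string $\pi\in\{*,0,1\}^{2d}$ with at most $L$ entries other than $*$. Let $M$ be the number of patterns, and let $b$ be the least integer with $F_b\ge2M$. Define
\[
k=b+3L,\qquad K=2d+k,\qquad R=(2k+2d+4)(L+1)4^{k+1}M,\qquad \delta=3^Kq^{-L-1}.
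\]
\begin{claim}\label{clm:param}
For every $\gamma\in(0,1)$ there are constants $\eta$ and $q$ such that, for all sufficiently large $d$,
\[
k\le d,\qquad 72R\le S^{\gamma},\qquad \delta\le S^{-2}.
\]
\end{claim}
\begin{proof}
For $d\ge1/\eta$ we have $\eta d\le L\le2\eta d$, so
\[
M\le2^L\sum_{j\le L}\binom{2d}{j}\le(4\mathrm{e}d/L)^L\le(4\mathrm{e}/\eta)^{2\eta d}.
\]
Also $b=O(\log M)$. Hence $k$ and $\log R$ are $O(\eta\log(1/\eta)\,d+\log d)$, with absolute implied constants. A small enough $\eta$ gives the first two bounds. Now take a prime $q\ge2^{7/\eta}$. Since $K\le3d$, we get $\delta\le(27/128)^d\le S^{-2}$.
\end{proof}

\subsection{Tournament sampling}\label{sec:tournament}
A \emph{seed} is a pair $r=(\rho,\xi)\in\F^{2d}\times\F^k$. We call its $K$ entries \emph{coins}, and write $\Omega=q^K$ for the number of seeds. For a pattern $\pi$, let $\rho[\pi]\in\F^{2d}$ be obtained from $\pi$ by replacing each $*$ by the entry of $\rho$ in the same position. The following procedure defines further symbols and relations.

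\begin{procedure}[Tournament for time $0\le t<T$ and seed $r=(\rho,\xi)$]\label{proc:tournament}
After round $\tau\in\{0,\dots,k\}$, level $j\in\{0,\dots,L\}$ holds the symbols $Y_\tau(j,i)$ for
\[
1\le i\le n_\tau(j):=F_{b+3j-\tau}.
\]
The full name of this symbol is $(t,\rho,\xi_1,\dots,\xi_\tau,j,i)$. In particular, seeds that differ only in later coins share it. Each symbol has one \emph{defining relation}, which also determines its true value.
\begin{enumerate}
\item List the $2M$ pairs $(\pi,h)$, with $\pi$ a pattern and $h\in\{1,2\}$, in lexicographic order. If the $i$-th pair is $(\pi,h)$ and $\rho[\pi]=u_1u_2$ with $u_1,u_2\in\F^d$, set
\[
Y_0(0,i)=X_t(u_h).
\]
Call $Y_0(0,i)$ the \emph{entrant} $(\pi,h)$. Set every other $Y_0(j,i)$ equal to $0$.
\item For $\tau=1,\dots,k$ and each level $j$, let $\nu=\lceil n_{\tau-1}(j)/2\rceil$ and set
\begin{align}\label{eq:match}
Y_\tau(j,i)=\begin{cases}
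Y_{\tau-1}(j,2i-1)+\xi_\tau\,Y_{\tau-1}(j,2i)&\text{if }i\le\nu,\\
Y_{\tau-1}\big(j-1,\,2(i-\nu)\big)&\text{if }i>\nu.
\end{cases}
\end{align}
A term whose indices are out of range is read as $0$.
\item The \emph{digest} is the view $H_t(r)=\{Y_k(j,1):0\le j\le L\}$.
\end{enumerate}
\end{procedure}

For the final time, put $H_T(r)=H_T=\{X_T(0^d)\}$ for every seed $r$.

In round $\tau$, the symbols $Y_{\tau-1}(j,2i-1)$ and $Y_{\tau-1}(j,2i)$ are \emph{opponents} in a match whose \emph{winner} is $Y_\tau(j,i)$. If $n_{\tau-1}(j)$ is odd, the last symbol has no opponent and is copied to the winner. If both opponents exist and $j<L$, the second one is copied to $Y_\tau(j+1,\lceil n_{\tau-1}(j+1)/2\rceil+i)$, which we call the \emph{loser}. This symbol exists because Claim~\ref{clm:fib} gives
\[
n_\tau(j+1)=\lceil n_{\tau-1}(j+1)/2\rceil+\lfloor n_{\tau-1}(j)/2\rfloor .
\]
Finally, $n_k(j)=F_{3j-3L}=1$, so every symbol of round $k$ belongs to the digest.

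\subsection{Witness tracking}\label{sec:tracking}
Fix $1\le t\le T$ and seeds $s$ and $r=(\rho,\xi)$. We describe a \emph{tracker} that knows the true values and reads the values that an assignment gives to symbols. It maintains a wrong symbol, the \emph{witness}, and it learns the coins of $r$ one at a time. The reduction never runs the tracker. It only lists the moves that the tracker could make.

\begin{procedure}[Tracking from $H_t(s)$ to $H_{t-1}(r)$]\label{proc:track}
The tracker reads each new witness when it moves to it. Some moves are called \emph{misses}. The tracker gives up instead of making its $(L+1)$-st miss.
\begin{enumerate}
\item Read $H_t(s)$. If no symbol is wrong, stop. Otherwise move to the first wrong symbol.
\item If $t<T$, repeat the following $k+1$ times. Read the at most two symbols on the right side of the defining relation of the witness, and move to the first wrong one.
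\item The witness is now some $X_t(y)=P_t(y;\varnothing)$. For $j=1,\dots,2d$, with current witness $P_t(y;z)$, read $P_t(y;z\zeta)$ for all $\zeta\in\F$, and then reveal $\rho_j$. If $P_t(y;z\rho_j)$ is wrong, move to it (a hit). Otherwise move to the first wrong symbol among $P_t(y;z0)$ and $P_t(y;z1)$ (a miss).
\item The witness is now $P_t(y;uv)$ with $uv=\rho[\pi]$, where the pattern $\pi$ has a $*$ for every hit and the chosen bit for every miss. Read $X_{t-1}(u)$ and $X_{t-1}(v)$. In the tournament for time $t-1$ and seed $r$, move to the entrant $(\pi,1)$ if $X_{t-1}(u)$ is wrong, and to the entrant $(\pi,2)$ otherwise.
\item For $\tau=1,\dots,k$, read the opponent of the witness if there is one, and then reveal $\xi_\tau$. Compute the value of the winner from the values read, using \eqref{eq:match}. If it differs from the true value, move to the winner (a hit). Otherwise move to the loser (a miss).
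\end{enumerate}
\end{procedure}

The possible moves form a rooted tree $\mathcal{T}(t,s,r)$. A node is a sequence of options with at most $L$ misses. There are at most $L+1$ options in Step 1, three per move in Step 3 (hit, miss to $0$, miss to $1$), and at most two per move elsewhere. A complete route has length $D=2k+2d+3$ if $t<T$, and $D=k+2d+2$ if $t=T$. The depths at which coins are revealed are the same on all routes.

For a node $c$, let $V_c$ be the set of all symbols read along the route to $c$, including those read at $c$ before the next coin is revealed or the next move is made. The root $o$ has $V_o=H_t(s)$, and views grow along edges. Neither the tree nor its views depend on $w$.

Let $G_c\subseteq\Sigma(V_c)$ be the set of assignments under which the tracker reaches $c$. Formally, $G_o$ is the set of wrong assignments in $\Sigma(V_o)$. For a child $c'$ of $c$, let $G_{c\to c'}$ be the set of $\sigma\in G_c$ under which the tracker chooses $c'$, and let
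\[
G_{c'}=\{\sigma\in\Sigma(V_{c'}):\sigma|_{V_c}\in G_{c\to c'}\}.
\]
For fixed $r$ and $c$, the sets $G_{c\to c'}$ are disjoint.

\begin{lemma}\label{lem:track}
The tree $\mathcal{T}(t,s,r)$ has the following properties.
\begin{enumerate}
\item It has at most $R$ nodes, and each view has $O(qd)$ symbols.
\item The nodes at depth $i$, their views, and their sets $G_c$ depend on $r$ only through the coins revealed in the first $i$ moves.
\item Let $c$ have depth less than $D$, and let $\sigma\in G_c$. If the next move uses no coin, the tracker moves to a child without a miss. If it uses a coin, then the move is a hit for all but at most two values of the coin. For the other values the tracker makes a miss, or gives up if it has already made $L$ misses.
\item If $c$ has depth $D$, its witness lies in $V_c\cap H_{t-1}(r)$ and is wrong under every $\sigma\in G_c$.
\end{enumerate}
\end{lemma}
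The proof is in Appendix~\ref{app:track}.

\subsection{The linear program}\label{sec:lp}
For a node $c$ of $\mathcal{T}(t,s,r)$, put $V_c^+=V_c\cup H_{t-1}(r)$. Let $\mathcal{E}(t,s,r)$ be the following list of nested pairs of views:
\begin{itemize}
\item $(V_c,V_{c'})$ and $(V_c^+,V_{c'}^+)$ for every edge $c\to c'$;
\item $(V_c,V_c^+)$ for every node $c$ of depth $D$;
\item $(H_{t-1}(r),V_o^+)$.
\end{itemize}
This list has at most $3R$ entries. Let $\mathcal{E}$ be the concatenation of the lists for all $t,s,r$, with repetitions kept. The LP has one vector $p_V\ge0$ for each \emph{distinct} view $V$ in $\mathcal{E}$. So if a view does not depend on a coin, neither do its weights. Define
\[
\viol_t(p)=\E_{s,r}\sum_{(U,V)\in\mathcal{E}(t,s,r)}\err(U,V),\qquad
\beta_t(p)=\E_r\;p_{H_t(r)}\big(\{\sigma:\sigma\text{ is wrong}\}\big),
\]
where $s$ and $r$ are independent uniform seeds.

\begin{lemma}\label{lem:step}
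For every input $w$, all nonnegative weights $p$, and all $1\le t\le T$,
\[
(1-\delta)\,\beta_t(p)\le\beta_{t-1}(p)+\viol_t(p).
\]
\end{lemma}
The proof is in Appendix~\ref{app:step}. Multiplying by $(1-\delta)^{t-1}\le1$ and summing over $t$ gives
\begin{align}\label{eq:chain}
(1-1/S)\,\beta_T(p)\le(1-\delta)^T\beta_T(p)\le\beta_0(p)+\sum_{t=1}^T\viol_t(p),
\end{align}
where the first inequality uses $T\delta\le1/S$.

\subsection{Proof of the main theorem}\label{sec:main}
\begin{theorem}\label{thm:main}
For every constant $\gamma\in(0,1)$ there is a deterministic logarithmic-space algorithm with the following property. Given a Boolean circuit with $S$ gates of fan-in at most two, a bound $1\le T\le S$ on its depth, and an input $w$, it outputs a rational matrix $A$ whose columns have $\ell_1$-norm at most $1$, such that
\begin{itemize}
\item if the circuit accepts $w$, then $\res(A)=0$;
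\item if the circuit rejects $w$, then $\res(A)\ge1/(TS^{\gamma})$.
\end{itemize}
The dimensions of $A$, and the numerators and denominators of its entries, are bounded by a polynomial in $S$ whose degree depends only on $\gamma$.
\end{theorem}

\begin{proof}
Circuits below a constant size are evaluated directly. Otherwise we pad the circuit so that $S=2^d$ and use the parameters of Claim~\ref{clm:param}. Padding at most doubles $S$, so it suffices to prove the lower bound $2/(TS^\gamma)$ for the padded size.

Let $m_V$ be the number of occurrences of the view $V$ in $\mathcal{E}$, in either position. Put $Z=\sum_Vm_V=2|\mathcal{E}|\le6TR\,\Omega^2$. The columns of $A$ are indexed by the pairs $(V,\sigma)$ with $\sigma\in\Sigma(V)$. A vector $x$ defines the weights $p_V(\sigma)=Z\,x(V,\sigma)/m_V$. Write $p_{H_T}(1)$ for the weight of the assignment $X_T(0^d)=1$. The entries of $Ax$ are the following linear forms in $x$, each divided by $3Z$:
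\begin{align}
&p_V|_U(\sigma)-p_U(\sigma)\qquad\text{for each entry $(U,V)$ of $\mathcal{E}$ and each }\sigma\in\Sigma(U),\label{eq:row1}\\
&\Omega^2\beta_0(p),\label{eq:row2}\\
&\Omega^2\Big(p_{H_T}(1)-\sum_{V,\sigma}x(V,\sigma)\Big).\label{eq:row3}
\end{align}

\hd{Normalization:}
The absolute coefficients of $p_V(\sigma)$ in \eqref{eq:row1} sum to at most $m_V$. This contributes at most $1/3$ to the norm of column $(V,\sigma)$. The coefficient of $p_V(\sigma)$ in \eqref{eq:row2} is at most $\Omega\cdot|\{r:H_0(r)=V\}|\le m_V$, since $H_0(r)$ occurs in $\mathcal{E}(1,s,r)$ for every $s$. Likewise $\Omega^2\le m_{H_T}$, since $H_T$ occurs in every $\mathcal{E}(T,s,r)$. No view is both $H_T$ and some $H_0(r)$, so these two terms together contribute at most $1/3$. The last term of \eqref{eq:row3} contributes $\Omega^2/(3Z)\le1/3$. Hence every column has norm at most $1$.

\hd{Correctness:}
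Suppose that the circuit accepts. Let each $p_V$ be the unit mass on the true values. The corresponding $x$ lies in the simplex, and all the forms \eqref{eq:row1}--\eqref{eq:row3} vanish.

Suppose that the circuit rejects, and let $x$ be any point of the simplex. The assignment $X_T(0^d)=1$ is wrong, so $\beta_T(p)\ge p_{H_T}(1)$. By \eqref{eq:chain},
\[
\frac{3Z}{\Omega^2}\|Ax\|_1=\sum_{t=1}^T\viol_t(p)+\beta_0(p)+|p_{H_T}(1)-1|
\ge\frac12p_{H_T}(1)+|p_{H_T}(1)-1|\ge\frac12 .
\]
Therefore $\res(A)\ge1/(36TR)\ge2/(TS^\gamma)$.

\hd{Space complexity:}
Since $q$ is constant and $k,L\le d$, a seed, a route, and the name of a symbol each take $O(d)$ bits. The numbers $M$ and $n_\tau(j)$ are $2^{O(d)}$. They, and the position of a pattern in the lexicographic order, can be computed by counting in space $O(d)$.

A view is specified by an $O(d)$-bit index, consisting of $t,s,r$, a route, and the type of the view. By replaying the route we can list its symbols one at a time in space $O(d)$. We can thus test membership in a view and equality of two views. We name each view by its first index, and compute $m_V$ and $Z$ by counting.

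By Lemma~\ref{lem:track}, a view has $O(d)$ symbols. An assignment, listed in the order of the symbol names, therefore takes $O(d)$ bits. To test whether it lies in $\Sigma(V)$, we run through the polynomially many relations. Checking \eqref{eq:end} takes one pass over the gates.

Only \eqref{eq:row2} depends on $w$. It needs the true values of the symbols in $H_0(r)$. Each is given by a formula of depth $k+1$ and fan-in two over $\F$, whose leaves are $0$ or values $\hat a_0(y)$. Depth-first evaluation stores $O(1)$ bits per level, recomputes the name of the current symbol from the path, and evaluates $\hat a_0(y)$ by one pass over the gates.

Thus the row and column indices have $O(d)$ bits, and each entry is a ratio of $O(d)$-bit integers computable in space $O(d)=O(\log S)$.
\end{proof}

\begin{remark}
The dependence on $T$ is essentially the best possible. The LP can be solved in $\tilde O(TS^\gamma)$ rounds \cite{She17,JT23}, so a polynomially larger gap would itself be a general method for reducing circuit depth. We have not tried to optimize the degree of the polynomial size.
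\end{remark}

\hd{Application to parallel optimization.}
The next two corollaries are proved in Appendix~\ref{app:cor}. Completeness refers to the gap decision versions of the problems.
\begin{corollary}\label{cor:complete}
For every constant $c>0$, the following problems on inputs of length $N$ are $\PP$-complete under logarithmic-space reductions:
\begin{enumerate}
\item approximating the value of a zero-sum matrix game with payoffs in $[-1,1]$ to additive error $N^{-c}$;
\item approximating $\max\{\mathbf{1}^{\top}z:Bz\le\mathbf{1},\,z\ge0\}$ within a factor $1+N^{-c}$, even if all entries of $B$ lie in $[1,3]$;
\item approximating the margin $\max_{\|f\|_2\le1}\min_j\langle f,v_j\rangle$ of points $v_j$ in the Euclidean unit ball to additive error $N^{-c}$.
\end{enumerate}
\end{corollary}

In \emph{mixed packing-covering feasibility at accuracy $\epsilon$}, we are given nonnegative $B,C,f,g$ and $1/\epsilon$ in unary. We must distinguish the case that some $z\ge0$ satisfies $Bz\le f$ and $Cz\ge g$ from the case that no $z\ge0$ satisfies $Bz\le(1+\epsilon)f$ and $Cz\ge g$.
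\begin{corollary}\label{cor:tight}
Suppose that, for some constant $c\in(0,1)$, LP feasibility or mixed packing-covering feasibility at accuracy $\epsilon$ has a parallel algorithm of work $\poly(N)$ and depth $\epsilon^{-(1-c)}N^{o(1)}$. Then, for every $\alpha>0$, every language in $\PP$ has logspace-uniform circuits of polynomial size and depth $O(\ell^\alpha)$ on inputs of length $\ell$.
\end{corollary}

\hd{Application to linear programming with preprocessing.}
The input $w$ enters our LP in one row only. Making that row the objective gives the following result, also proved in Appendix~\ref{app:cor}.
\begin{corollary}\label{cor:fixed}
For every language $\mathcal{L}\in\PP$ there are a constant $c>0$ and two logarithmic-space algorithms. The first maps $1^\ell$ to a linear description, of length $N$, of a polytope $Q_\ell$ in the nonnegative orthant. The second maps $w\in\{0,1\}^\ell$ to a nonnegative vector $g_w$. If $w\in\mathcal{L}$, then $\max_{p\in Q_\ell}\langle g_w,p\rangle=1$. Otherwise $\langle g_w,p\rangle\le N^{-c}$ for every $p\in Q_\ell$.
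\end{corollary}
\begin{remark}
A polynomial factor is the right order here. If preprocessing stores the maximum $u_i$ of each coordinate over $Q_\ell$, then $\max_i g_w(i)u_i$ approximates the optimum within a factor $N$.
\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:track}}\label{app:track}
\begin{proof}
The options in Steps 1 to 5 can be chosen in at most $L+1$, $2^{k+1}$, $M$, $2$, and $2^k$ ways, respectively. For Step 3 this holds because the options spell a pattern, and a partial pattern can be completed by stars. So each of the at most $2k+2d+4$ depths has at most $(L+1)4^{k+1}M$ nodes. The root view has at most $L+1$ symbols, and each move adds at most $q+1$. This proves statement 1.

For statement 2, we inspect the symbols read. Steps 1 and 2 do not involve $r$. The symbols read in Step 3 before $\rho_j$ is revealed are determined by $y$ and by $z\in\F^{j-1}$, hence by $s$, the route, and $\rho_1,\dots,\rho_{j-1}$. In Step 4, all of $\rho$ is known, and the names of the entrants involve no coin of $\xi$. The symbols read in Step 5 before $\xi_\tau$ is revealed belong to rounds at most $\tau-1$, so their names involve only $\rho,\xi_1,\dots,\xi_{\tau-1}$. Each choice of the tracker depends only on the values read, their true values, and the coins revealed so far. The statement follows by induction on the depth.

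For statements 3 and 4, we show by induction that at every node $c\ne o$ the witness is wrong under every $\sigma\in G_c$, and that the prescribed move exists. For a symbol in $V_c$, call its value under $\sigma$ minus its true value its \emph{error}. Recall that $\sigma$ and the true values both satisfy all relations inside $V_c$.

\emph{Step 1.} Every $\sigma\in G_o$ has a wrong symbol by definition.

\emph{Step 2.} The defining relation of the witness lies inside $V_c$. If no symbol on its right side were wrong, the witness would not be wrong. After $k$ moves the witness belongs to round $0$. It is an entrant, because a symbol defined to be $0$ cannot be wrong. The next move therefore reaches some $X_t(y)$.

\emph{Step 3.} Let $e(\zeta)$ be the error of $P_t(y;z\zeta)$. By \eqref{eq:deg}, $e$ is a polynomial of degree at most $2$. By \eqref{eq:sum}, $e(0)+e(1)$ is the error of the witness, which is nonzero. So $e$ has at most two roots, and all other values of $\rho_j$ give a hit. Moreover, one of $e(0),e(1)$ is nonzero, so a miss also leads to a wrong symbol.

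\emph{Step 4.} The route has at most $L$ misses, so $\pi$ is a pattern. By \eqref{eq:end}, one of $X_{t-1}(u)$ and $X_{t-1}(v)$ is wrong. The view of the chosen child contains that symbol and the corresponding entrant. The defining relation of the entrant makes it wrong as well.

\emph{Step 5.} Let $e,e'$ be the errors of the first and second symbols of the match, with $e'=0$ if there is no second symbol. One of these symbols is the witness, so $(e,e')\ne(0,0)$. By \eqref{eq:match}, the winner has error $e+\xi_\tau e'$ in every extension of $\sigma$ that satisfies the relations. This vanishes for at most one value of $\xi_\tau$. When it vanishes, $e'\ne0$, so the second symbol exists. The current level equals the number of misses made in Step 5. Unless the tracker gives up, this level is less than $L$, so the loser exists and has error $e'\ne0$.

After Step 5, the witness is a symbol of round $k$ in the tournament for time $t-1$ and seed $r$. It therefore lies in $H_{t-1}(r)$.
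\end{proof}

\section{Proof of Lemma~\ref{lem:step}}\label{app:step}
\begin{proof}
Fix $t$ and $s$, and let $r$ be uniform. Write $|c|$ for the depth of a node of $\mathcal{T}(t,s,r)$. We make two passes through the tree. The first shows that almost all of the wrong mass at the root reaches depth $D$. The second shows that this mass is counted at most once in the wrong mass of $H_{t-1}(r)$.

\hd{First pass.}
For a node $c$, let $\mu(c)$ be the number of misses on its route, and let $\kappa(c)$ be the number of coins not yet revealed. Define
\[
\theta_c=3^{\kappa(c)}q^{\mu(c)-L-1},\qquad \varphi_c=\max\{0,1-\theta_c\},\qquad
\Phi_i=\E_r\sum_{|c|=i}\varphi_c\,p_{V_c}(G_c).
\]
Then $0\le\varphi_c\le1$ and $\Phi_0=(1-\delta)\,p_{H_t(s)}(G_o)$.

Let $i<D$, and condition on the coins revealed in the first $i$ moves. By statement 2 of Lemma~\ref{lem:track}, this fixes the nodes $c$ of depth $i$, the sets $G_c$, and the vectors $p_{V_c}$. We claim that, for each such $c$ and each $\sigma\in G_c$,
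\begin{align}\label{eq:mw}
\E\Big[\sum_{c'\text{ child of }c}\varphi_{c'}\,\mathbf{1}[\sigma\in G_{c\to c'}]\Big]\ge\varphi_c ,
\end{align}
where the expectation is over the remaining coins.

If the next move uses no coin, the tracker chooses a child with $\varphi_{c'}=\varphi_c$, and \eqref{eq:mw} holds with equality. Otherwise, let $\theta'=\theta_c/3$ after a hit and $\theta'=q\theta_c/3$ in the other case. The sum in \eqref{eq:mw} equals $\max\{0,1-\theta'\}$. This is true also when the tracker gives up, since then $\mu(c)=L$ and $\theta'=3^{\kappa(c)-1}\ge1$. By statement 3 of Lemma~\ref{lem:track},
\[
\E\,\theta'\le\frac{\theta_c}{3}\Big(1+q\cdot\frac2q\Big)=\theta_c .
\]
Hence $\E\max\{0,1-\theta'\}\ge\max\{0,1-\E\,\theta'\}\ge\varphi_c$, which proves \eqref{eq:mw}.

By \eqref{eq:transfer}, we have $p_{V_{c'}}(G_{c'})\ge p_{V_c}(G_{c\to c'})-\err(V_c,V_{c'})$. Multiply by $\varphi_{c'}$, sum over the edges leaving depth $i$, and apply \eqref{eq:mw} with the nonnegative weights $p_{V_c}(\sigma)$. This gives
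\begin{align}\label{eq:first}
\Phi_{i+1}\ge\Phi_i-\E_r\sum_{c\to c',\ |c|=i}\err(V_c,V_{c'}).
\end{align}

\hd{Second pass.}
For each $r$, write $H=H_{t-1}(r)$ and define
\[
G_c^+=\{\sigma\in\Sigma(V_c^+):\sigma|_{V_c}\in G_c\text{ and }\sigma|_H\text{ is wrong}\},\qquad
\Psi_i=\E_r\sum_{|c|=i}p_{V_c^+}(G_c^+).
\]
At depth $D$, the condition on $\sigma|_H$ follows from $\sigma|_{V_c}\in G_c$, by statement 4 of Lemma~\ref{lem:track}. So \eqref{eq:transfer} and $\varphi_c\le1$ give
\begin{align}\label{eq:turn}
\Psi_D\ge\Phi_D-\E_r\sum_{|c|=D}\err(V_c,V_c^+).
\end{align}
For an edge $c\to c'$, let $G^+_{c\to c'}=\{\sigma\in G_c^+:\sigma|_{V_c}\in G_{c\to c'}\}$. The set $G_{c'}^+$ consists exactly of the assignments in $\Sigma(V_{c'}^+)$ whose restriction to $V_c^+$ lies in $G^+_{c\to c'}$. For fixed $r$ and $c$, the sets $G^+_{c\to c'}$ are disjoint subsets of $G_c^+$. By \eqref{eq:transfer} and nonnegativity,
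\begin{align}\label{eq:second}
\Psi_i\ge\Psi_{i+1}-\E_r\sum_{c\to c',\ |c|=i}\err(V_c^+,V_{c'}^+).
\end{align}
Every assignment in $G_o^+$ is wrong on $H$. One more use of \eqref{eq:transfer} gives
\begin{align}\label{eq:last}
\beta_{t-1}(p)\ge\Psi_0-\E_r\,\err(H,V_o^+).
\end{align}

Add \eqref{eq:first} and \eqref{eq:second} for all $0\le i<D$, together with \eqref{eq:turn} and \eqref{eq:last}. Each entry of $\mathcal{E}(t,s,r)$ appears exactly once, so
\[
\beta_{t-1}(p)\ge(1-\delta)\,p_{H_t(s)}(G_o)-\E_r\sum_{(U,V)\in\mathcal{E}(t,s,r)}\err(U,V).
\]
Averaging over $s$ proves the lemma.
\end{proof}

\section{Proofs of the corollaries}\label{app:cor}
In this section $A$ is the $m\times n$ matrix of Theorem~\ref{thm:main}, its columns are $v_1,\dots,v_n$, the constant $\gamma$ is rational, and $\epsilon=1/\lceil TS^\gamma\rceil$.

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
All three problems can be solved in polynomial time, for example by the ellipsoid method. For hardness, take $T=S$ and $\gamma=1/2$.

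Let $A'$ be obtained by stacking $A$ on $-A$. The game with matrix $A'$, in which the column player minimizes, has value $v=\min_{x\in\Delta_n}\|Ax\|_\infty$. This is $0$ if the circuit accepts and at least $\epsilon/m$ if it rejects.

Let $B$ be obtained by adding $2$ to every entry of $A'$. Writing $z=\lambda x$ with $x\in\Delta_n$ shows that the packing LP has optimum $1/(2+v)$. The two cases differ by a factor of at least $1+\epsilon/(2m)$.

The columns $v_j$ lie in the Euclidean unit ball. By the minimax theorem their margin is $\min_{x\in\Delta_n}\|Ax\|_2$, which is $0$ or at least $\epsilon/\sqrt m$.

All these gaps are $1/\poly(S)$, and repeating columns changes none of the optima. Polynomially many repetitions make $N^{-c}<\epsilon/(8m)$, and then an approximation distinguishes the two cases.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
We first reduce LP feasibility at accuracy $\epsilon$ to mixed packing-covering feasibility at accuracy $\epsilon/2$. Let $A^+$ and $A^-$ be the entrywise positive and negative parts of $A$. Consider the system in $z^+,z^-\ge0$ given by
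\[
z_i^++z_i^-\le1\quad\text{for all }i,\qquad
\sum_i\big(A^+_{ij}z_i^++A^-_{ij}z_i^-\big)\ge\frac{\|v_j\|_1+\epsilon}{2}\quad\text{for all }j.
\]
The left side of the $j$-th covering constraint equals
\[
\frac12\sum_i|A_{ij}|(z_i^++z_i^-)+\frac12\langle v_j,z^+-z^-\rangle .
\]
If $\res(A)\ge\epsilon$, the minimax theorem gives $f\in[-1,1]^m$ with $\langle v_j,f\rangle\ge\epsilon$ for all $j$. Then $z^\pm=(\mathbf{1}\pm f)/2$ is feasible. Conversely, suppose that the covering constraints hold and $z_i^++z_i^-\le1+\epsilon/2$ for all $i$. Since $\|v_j\|_1\le1$, we get $\langle v_j,z^+-z^-\rangle\ge\epsilon/2$ for all $j$, so $\res(A)>0$. It is therefore enough to treat LP feasibility.

We may assume that $c$ is rational. Suppose that a language has logspace-uniform circuits of size $S=\poly(\ell)$ and depth at most $T=O(\ell^a)$, for a rational $a>0$. Choose $\gamma$ so that $S^\gamma=O(\ell^{ac/4})$. Compose the reduction of Theorem~\ref{thm:main} with the assumed algorithm. Since $N=\poly(\ell)$, this gives logspace-uniform circuits for the same language, of polynomial size and depth
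\[
O(\log^2\ell)+\ell^{\,a(1+c/4)(1-c)+o(1)}=O\big(\ell^{\,a(1-c/2)}\big).
\]
Every language in $\PP$ satisfies the supposition for some $a$. A constant number of repetitions brings the exponent below $\alpha$, and the size stays polynomial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
Take logspace-uniform circuits for $\mathcal{L}$, padded so that $S=2^d\ge\ell$ and Claim~\ref{clm:param} holds with $\gamma=1/2$. Let $T=S$. Let $Q_\ell$ be the set of nonnegative weights $p$ such that every $p_V$ has total mass $1$, $p_V|_U=p_U$ for all $(U,V)\in\mathcal{E}$, and $p_{H_T}(1)=1$. This polytope does not depend on $w$. Define
\[
\langle g_w,p\rangle=\E_r\,p_{H_0(r)}(\text{the true values on }H_0(r)),
\]
which equals $1-\beta_0(p)$ on $Q_\ell$. Both $Q_\ell$ and $g_w$ are computable in logarithmic space, as in the proof of Theorem~\ref{thm:main}.

If $w\in\mathcal{L}$, the unit masses on the true values lie in $Q_\ell$ and attain the largest possible value $1$. If $w\notin\mathcal{L}$, every $p\in Q_\ell$ has $\beta_T(p)=1$ and no violation. Then \eqref{eq:chain} gives $\langle g_w,p\rangle\le1/S$. Since $N=S^{O(1)}$, this is at most $N^{-c}$ for a constant $c>0$.
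\end{proof}

\end{document}
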